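\documentclass{article}
\usepackage[left=3.2cm,right=3.2cm]{geometry}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\title{Concentration and mesoscopic fluctuations\\ for log-gases in an arbitrary external field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that smooth linear statistics of a one-dimensional log-gas have sub-Gaussian fluctuations of order one, with explicit constants which depend only on the inverse temperature $\beta>0$. The bound is uniform in the number of particles, in the scale and in the reference measure, which is arbitrary. It also holds for every polynomial ensemble. The proof combines a discrete Pr\'ekopa--Leindler inequality with an exact formula for the energy released by interlacing two configurations.
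For $\beta$-ensembles with any locally H\"older confining potential, we obtain a local law and rigidity of the counting function at the optimal order $\log N$, with no assumption on the equilibrium measure. We then prove the Central Limit Theorem for all $\beta>0$ and at all mesoscopic scales in the bulk, provided that $V''\in L^p$ near the point of observation for some $p>1$. Further applications concern the regularized characteristic polynomial and the global CLT without any hypothesis at the edges.
\end{abstract}

\tableofcontents

\section{Introduction and results}

The log-gas with $N$ particles, inverse temperature $\beta>0$ and reference measure $\mu$ is the probability measure
\begin{equation}\label{gas}
Z^{-1}\Delta(\lambda)^\beta\,\mu(d\lambda_1)\cdots\mu(d\lambda_N)\ ,\qquad \Delta(\lambda)=\prod_{i<j}|\lambda_i-\lambda_j|\ .
\end{equation}
Here $\mu$ is any $\sigma$-finite Borel measure on $\R$ for which $0<Z<\infty$. If $\mu(dx)=e^{-\beta NV(x)/2}dx$, this is the $\beta$-ensemble with potential $V$, denoted by $\P_N^V$. For $\beta=2$ it describes the spectrum of a unitary invariant ensemble. We also consider \textbf{polynomial ensembles}, that is, probability measures on $\{\lambda_1<\dots<\lambda_N\}$ of the form
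\begin{equation}\label{PE}
Z^{-1}\Delta(\lambda)\det_{N\times N}\big[w_k(\lambda_j)\big]\,\mu(d\lambda_1)\cdots\mu(d\lambda_N)
\end{equation}
with a nonnegative determinant. These determinantal processes include matrix models with an external source and the squared singular values of products of Ginibre matrices \cite{KS}.

Let $\Xi_N=\sum_j\delta_{\lambda_j}$ and $\nu_N=\Xi_N-\E\,\Xi_N$. Given a point $x_0$ and a scale $\ell>0$, we write $f_\ell(x)=f((x-x_0)/\ell)$. Our test functions belong to the Hilbert space $\W$ of absolutely continuous $f:\R\to\R$ which vanish at $\pm\infty$ and satisfy
\[
[f]^2:=\pi\int_\R(1+x^2)f'(x)^2\,dx<\infty\ .
\]
This space contains the Lipschitz functions with compact support and the real and imaginary parts of resolvents. Our main result is that the fluctuations of the linear statistics $\Xi_Nf_\ell$ are always of order at most one.

\begin{theorem}\label{thm:conc}
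Consider the log-gas \eqref{gas} with any $\beta>0$, $N\ge1$ and $\mu$. For all $f\in\W$, $x_0\in\R$, $\ell>0$ and $r\ge0$,
\begin{equation}\label{conc}
\P\big(|\nu_Nf_\ell|>(1+r)[f]\big)\le2e^{-\pi^2\beta r^2/4}\ ,\qquad
\operatorname{Var}\big[\Xi_Nf_\ell\big]\le\big(1+\beta^{-1/2}\big)^2[f]^2\ .
\end{equation}
The same bounds hold, with $\beta=1$, for every polynomial ensemble \eqref{PE}.
\end{theorem}

\proof Section~\ref{sect:conc}.\qed\\

The measure $\mu$ may be discrete or singular and may depend on $N$. The point $x_0$ may lie in the bulk, at an edge or at a critical point, and $\ell$ may be macroscopic, mesoscopic or microscopic. For the log-gas with $\beta=2$, a variance bound of this kind follows from the Christoffel--Darboux formula \cite{BD14}. For general $\beta$, bounds of order one have been derived from convexity of $V$, from the loop equations or by transport. The last two methods use several derivatives of $V$ and assumptions on the equilibrium measure \cite{Jo,Shc,BG,BLS,LLW,BMP}. Without such assumptions, the best bound known to us for a Lipschitz statistic is of order $\sqrt{N\log N}$ \cite{MM}. One cannot expect a Gaussian limit in the generality of theorem~\ref{thm:conc}, as the multi-cut case already shows \cite{Pa}.

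We now specialize to $\P^V_N$, where throughout the paper $V$ is continuous and
\begin{equation}\label{growth}
\lim_{|x|\to\infty}\frac{V(x)}{\log(1+x^2)}=+\infty\ .
\end{equation}
The empirical measure $\Xi_N/N$ converges to a compactly supported \textbf{equilibrium measure} $\mu_V$. Let
\[
\Nc(x)=\#\{j:\lambda_j>x\}\ ,\qquad s_N(z)=\frac1N\sum_j\frac1{\lambda_j-z}\ ,\qquad m_V(z)=\int\frac{\mu_V(dy)}{y-z}\ .
\]

\begin{theorem}\label{thm:rigid}
Let $\beta>0$ and let $V$ be locally H\"older continuous. For every $D>0$ there exists $C$ such that, for large $N$, the following estimates hold with $\P_N^V$-probability at least $1-N^{-D}$:
\begin{align}
&\sup_{x\in\R}\big|\Nc(x)-\E\,\Nc(x)\big|\le C\log N\ ,\label{rigid1}\\
&\big|s_N(z)-m_V(z)\big|\le\frac{C\log N}{N\Im z}\qquad\text{for all }z\text{ with }\Im z\ge1/N\ ,\label{rigid2}\\
&\sup_{x\in\R}\big|\Nc(x)-N\mu_V(x,\infty)\big|\le C(\log N)^2\ .\label{rigid3}
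\end{align}
\end{theorem}

\proof Section~\ref{sect:rigid}.\qed\\

The order $\log N$ in \eqref{rigid1} is attained by the GUE \cite{CFLW}. Rigidity was established in \cite{BEY} for regular one-cut potentials of class $C^4$, and in \cite{Li} in the bulk of regular multi-cut ensembles. For analytic regular one-cut potentials, \cite{BMP} gives estimates which are sharper than \eqref{rigid2} and \eqref{rigid3}. In theorem~\ref{thm:rigid}, the support of $\mu_V$ may have infinitely many components and $\mu_V$ need not have a density.

Our next result identifies the fluctuations at \textbf{mesoscopic} scales. Recall the norm
\[
\|f\|_{H^{1/2}}^2=\frac1{4\pi^2}\iint_{\R^2}\Big(\frac{f(x)-f(y)}{x-y}\Big)^2dx\,dy\ .
\]

\begin{theorem}\label{thm:clt}
Let $\beta>0$ and $x_0\in\R$. Suppose that, in a neighborhood of $x_0$, the potential $V$ belongs to $W^{2,p}$ for some $p>1$ and $\mu_V$ has a continuous positive density $\varrho_V$. If $\ell=\ell_N\to0$ and $N\ell\to\infty$, then for every $f\in\W$, under $\P_N^V$,
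\begin{equation}\label{clt}
\nu_Nf_\ell\ \Rightarrow\ \mathrm N\Big(0,\frac2\beta\|f\|_{H^{1/2}}^2\Big)\ .
\end{equation}
\end{theorem}

\proof Section~\ref{sect:clt}.\qed\\

For $\beta=2$, analytic $V$ and $\ell=N^{-\alpha}$, this CLT is due to Lambert \cite{La}, who derived it from the asymptotics of the correlation kernel; see \cite{BD16} for non-varying weights. For general $\beta$, it was proved by Bekerman and Lodhia \cite{BL} for regular one-cut potentials of class $C^7$, and extended by Peilen \cite{Pe}. We refer to \cite{La21} for the circular ensembles and to \cite{DLP} for temperatures which grow with $N$. The results for general $\beta$ rely on a local law which requires smoothness and regularity assumptions on the whole spectrum. Theorem~\ref{thm:conc} removes this requirement. Away from $x_0$, the potential in theorem~\ref{thm:clt} is merely continuous, and near $x_0$ it may be as rough as $|x-x_0|^{1+\epsilon}$. We do not claim that the local hypothesis is optimal, and we do not treat test functions which are only in $H^{1/2}$.\\

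Theorem~\ref{thm:conc} is a special case of a general inequality. Let $x$ and $y$ be two subsets of $\R$ with $N$ points each, and list their $2N$ points, with multiplicity, in nondecreasing order. We denote by $x^\circ$ the points of odd rank and by $y^\circ$ those of even rank. These are again sets of $N$ points, and they interlace. We say that a Borel function $\mathcal D\ge0$ on $N$-point sets \textbf{favors interlacing} if
\begin{equation}\label{favor}
\mathcal D(x)\,\mathcal D(y)\le\mathcal D(x^\circ)\,\mathcal D(y^\circ)\qquad\text{for all }x,y\ .
\end{equation}

\begin{theorem}\label{thm:main}
Let $\beta>0$, let $\mu$ be $\sigma$-finite and let $\mathcal D$ favor interlacing. Consider a probability measure of the form $Z^{-1}\Delta(\lambda)^\beta\mathcal D(\lambda)\prod_j\mu(d\lambda_j)$. If $\psi$ is real and integrable on $\{s<t\}$ and
\begin{equation}\label{rep}
f(x)=\iint_{s<x\le t}\psi(s,t)\,ds\,dt\ ,
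\end{equation}
then
\begin{equation}\label{main}
\log\E\,e^{\nu_Nf}\ \le\ \log\E\,e^{\Xi_Nf}+\log\E\,e^{-\Xi_Nf}\ \le\ \iint_{s<t}\Big(|\psi(s,t)|+\frac{(t-s)^2}\beta\psi(s,t)^2\Big)ds\,dt\ .
\end{equation}
\end{theorem}

\proof Section~\ref{sect:main}.\qed\\

The idea is to use the counting function as the variable, instead of the positions of the particles. The external field then becomes linear and the logarithmic energy becomes a convex quadratic form, so that the regularity of $V$ plays no role. The price is that the counting function takes integer values, and this produces the term $|\psi|$. Deducing concentration from the Pr\'ekopa--Leindler inequality goes back to Maurey \cite{Ma}, and the discrete version that we use is due to Klartag and Lehec \cite{KL}. Related log-concavity properties of integer height functions appear in \cite{Sh}. A different use of log-concavity for the Gaussian $\beta$-ensembles, through Lorentzian polynomials, was made recently in \cite{Zh}.

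We prove theorem~\ref{thm:main} in section~\ref{sect:main} and deduce theorems~\ref{thm:conc}--\ref{thm:clt} in section~\ref{sect:gas}. Section~\ref{sect:fbm} concerns the regularized characteristic polynomial. In appendix~\ref{A:global}, we prove the global CLT in the one-cut regime, for an arbitrary behavior of $\mu_V$ at the edges.

\section{Proof of theorem~\ref{thm:main}}\label{sect:main}

For a finite set $x$ and $s<t$, let $n_x(s,t)=\#\big(x\cap(s,t]\big)$. The energy released by interlacing two configurations is given by the following identity.

\begin{lemma}\label{lem:energy}
Let $x,y$ be two $N$-point sets and let $d=n_x-n_y$. Then
\begin{equation}\label{energy}
\log\frac{\Delta(x^\circ)\Delta(y^\circ)}{\Delta(x)\Delta(y)}=\iint_{s<t}\Big\lfloor\frac{d(s,t)^2}4\Big\rfloor\frac{ds\,dt}{(t-s)^2}\ .
\end{equation}
\end{lemma}

\proof For $a<b$, as $R\to\infty$,
\[
\int_{-R}^a\int_b^R\frac{dt\,ds}{(t-s)^2}=\log\frac{(R-a)(R+b)}{2R(b-a)}=\log\frac R2-\log(b-a)+o(1)\ .
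\]
Summing over all pairs $a<b$ of points of $x$ gives
\begin{equation}\label{pairs}
\iint_{-R<s<t<R}\binom{n_x(s,t)}2\frac{ds\,dt}{(t-s)^2}=\binom N2\log\frac R2-\log\Delta(x)+o(1)\ .
\end{equation}
By construction, $n_{x^\circ}+n_{y^\circ}=n_x+n_y$ and $|n_{x^\circ}-n_{y^\circ}|\le1$. Thus $(n_{x^\circ}-n_{y^\circ})^2$ equals $1$ if $d$ is odd and $0$ if $d$ is even, and
\[
\binom{n_x}2+\binom{n_y}2-\binom{n_{x^\circ}}2-\binom{n_{y^\circ}}2=\frac{d^2-(n_{x^\circ}-n_{y^\circ})^2}4=\Big\lfloor\frac{d^2}4\Big\rfloor\ .
\]
We combine the four copies of \eqref{pairs} with these signs. The terms $\log(R/2)$ cancel, and \eqref{energy} follows by monotone convergence.\qed\\

We need the discrete Pr\'ekopa--Leindler inequality, where integer parts are taken coordinatewise.

\begin{theorem}[\cite{KL}, see also \cite{HKS}]\label{thm:PL}
If $F,G,H,K:\Z^n\to[0,\infty)$ satisfy
\[
F(h)\,G(h')\le H\Big(\Big\lfloor\frac{h+h'}2\Big\rfloor\Big)K\Big(\Big\lceil\frac{h+h'}2\Big\rceil\Big)\qquad\text{for all }h,h'\in\Z^n\ ,
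\]
then $\sum F\sum G\le\sum H\sum K$.
\end{theorem}

The case $n=1$ is proved in \cite{KL}. The general case follows by induction, since summing over one coordinate preserves the hypothesis.\\

\noindent{\it Proof of theorem~\ref{thm:main}.} The first inequality in \eqref{main} is Jensen's. Let $B$ be the r.h.s.\ of \eqref{main} and write $f(x)=\sum_{a\in x}f(a)$ when $x$ is a configuration. By \eqref{rep}, $f(x)-f(y)=\iint\psi\,d$ with $d=n_x-n_y$. If $k=(|d|-1)_+$, then $|d|\le1+k$ and $\lfloor d^2/4\rfloor\ge k^2/4$. Hence
\[
\psi\,d-\frac{\beta\lfloor d^2/4\rfloor}{(t-s)^2}\le|\psi|+|\psi|k-\frac{\beta k^2}{4(t-s)^2}\le|\psi|+\frac{(t-s)^2\psi^2}\beta\ .
\]
We integrate this inequality and use lemma~\ref{lem:energy}. For all $N$-point sets $x,y$, we obtain
\begin{equation}\label{key}
e^{f(x)-f(y)}\Delta(x)^\beta\Delta(y)^\beta\le e^B\Delta(x^\circ)^\beta\Delta(y^\circ)^\beta\ .
\end{equation}

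Suppose first that $\mu$ is supported on finitely many points $a_1<\dots<a_n$. Let $P(x)$ be the probability of the configuration $x$. The pairs $(x,y)$ and $(x^\circ,y^\circ)$ contain the same points with the same multiplicities, so they carry the same product of weights $\mu(\{a_k\})$. By \eqref{favor} and \eqref{key},
\begin{equation}\label{key2}
P(x)e^{f(x)}\cdot P(y)e^{-f(y)}\le e^BP(x^\circ)P(y^\circ)\ .
\end{equation}
We encode $x$ by the vector $h^x\in\Z^n$ with $h^x_k=\#\big(x\cap(-\infty,a_k]\big)$. Among the first $m$ entries of a list, $\lceil m/2\rceil$ have odd rank, so that
\[
h^{x^\circ}=\Big\lceil\frac{h^x+h^y}2\Big\rceil\ ,\qquad h^{y^\circ}=\Big\lfloor\frac{h^x+h^y}2\Big\rfloor\ .
\]
We regard $P$ and $Pe^{\pm f}$ as functions on $\Z^n$ which vanish at the vectors that encode no configuration. Then \eqref{key2} is the hypothesis of theorem~\ref{thm:PL} for $F=Pe^f$, $G=Pe^{-f}$, $H=e^BP$ and $K=P$. Its conclusion is $\E\,e^{\Xi_Nf}\,\E\,e^{-\Xi_Nf}\le e^B$.

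For a general $\mu$, note that \eqref{favor} is preserved when $\mathcal D$ is multiplied by a one-body weight $\prod_jw(\lambda_j)$. We may therefore assume that $\mu$ is a probability measure. Let $\mu_n$ be the empirical measure of $n$ independent samples from $\mu$. Since $f$ is bounded, the three symmetric functions $\Delta^\beta\mathcal D$ and $\Delta^\beta\mathcal De^{\pm f}$ are $\mu^{\otimes N}$-integrable, and they vanish on the diagonals. By the strong law of large numbers for $U$-statistics, their integrals against $\mu_n^{\otimes N}$ converge almost surely to their integrals against $\mu^{\otimes N}$. The inequality passes to the limit.\qed

\begin{remark}\label{rk:examples}
The log-gas corresponds to $\mathcal D=1$. By lemma~\ref{lem:energy}, one can also take $\mathcal D(\lambda)=\Delta(T(\lambda))^{\beta'}$ with $T$ increasing and $\beta'>0$, which covers the Muttalib--Borodin ensembles at all temperatures. For polynomial ensembles we use an inequality of Skandera \cite{Sk}, in the form given in \cite{FP}: if all the maximal minors $M_I$ of a real $N\times n$ matrix are nonnegative, then $M_IM_J\le M_{I^\circ}M_{J^\circ}$ for all $N$-element sets of columns $I,J$. (It is stated there on the positive Grassmannian and extends to the closure, which is the nonnegative Grassmannian.) Applied to the matrix $[w_k(a)]$, $a\in x\cup y$, it says that $\mathcal D(\lambda)=\det[w_k(\lambda_j)]$ favors interlacing. Thus theorem~\ref{thm:main} applies to \eqref{PE} with $\beta=1$.
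\end{remark}

\section{Log-gases in an external field}\label{sect:gas}

\subsection{Concentration estimates}\label{sect:conc}

\noindent{\it Proof of theorem~\ref{thm:conc}.} Let $q(x)=1/\pi(1+x^2)$ and
\[
\psi(s,t)=f'(s)q(t)-f'(t)q(s)\ .
\]
Since $f$ vanishes at $\pm\infty$, the r.h.s.\ of \eqref{rep} equals $f(x)\int_x^\infty q+f(x)\int_{-\infty}^xq=f(x)$. By the Cauchy--Schwarz inequality, $\iint_{s<t}|\psi|\le\int|f'|\le[f]$. Moreover $(t-s)^2\le(1+s^2)(1+t^2)$ and $\int f'=0$, so that
\[
\iint_{s<t}(t-s)^2\psi^2\le\frac12\iint_{\R^2}(1+s^2)(1+t^2)\psi^2=\frac1\pi\int(1+s^2)f'(s)^2ds=\frac{[f]^2}{\pi^2}\ .
\]
The function $f_\ell$ is represented by $\ell^{-2}\psi\big(\frac{s-x_0}\ell,\frac{t-x_0}\ell\big)$, for which these two integrals are unchanged. By theorem~\ref{thm:main} and remark~\ref{rk:examples}, for all $\theta\in\R$,
\[
\log\E\,e^{\theta\nu_Nf_\ell}\le|\theta|\,[f]+\frac{\theta^2[f]^2}{\pi^2\beta}\ .
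\]
Markov's inequality with $\theta=\pm\pi^2\beta r/(2[f])$ gives the tail bound in \eqref{conc}. Integrating it yields $\E\big(|\nu_Nf_\ell|/[f]-1\big)_+^2\le8/(\pi^2\beta)\le1/\beta$, and the variance bound follows from the triangle inequality.\qed

\begin{remark}
Take $N=1$ and let $\mu$ give equal mass to two points $a,b$. The variance is then $(f(a)-f(b))^2/4$ for every $\beta$. So the constant in \eqref{conc} cannot tend to $0$ as $\beta\to\infty$, and $[f]$ cannot be replaced by $\|f\|_{H^{1/2}}$.
\end{remark}

For a random variable $X$, we write $\|X\|_2=(\E|X|^2)^{1/2}$. Complex test functions are handled through their real and imaginary parts.

\begin{lemma}\label{lem:Lp}
Let $p>1$. If $f\in W^{1,p}(\R)$ is supported in an interval $I$, then for every log-gas,
\begin{equation}\label{Lp}
\|\nu_Nf\|_2\le C_{\beta,p}\,|I|^{1-1/p}\|f'\|_{L^p}\ .
\end{equation}
\end{lemma}

\proof For $p=\infty$ this is theorem~\ref{thm:conc}, with $x_0\in I$ and $\ell=|I|$. In general $\int f'=0$, and the atomic decomposition of the Hardy space \cite[Thm.~A]{CW} gives $f'=\sum_kc_ka_k$ in $L^1$, with $\sum|c_k|\le C_p|I|^{1-1/p}\|f'\|_{L^p}$. Here each $a_k$ has mean zero, is supported in an interval $I_k$ and satisfies $|a_k|\le1/|I_k|$. The series of primitives converges uniformly to $f$, and we apply the case $p=\infty$ to each term.\qed\\

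For the counting function, the flexibility in the choice of $\psi$ allows us to treat all scales at once.

\begin{proposition}\label{prop:count}
In the setting of theorem~\ref{thm:main}, suppose that all the particles lie in an interval of length $L$. Suppose also that, for some $0<\delta<L$, we have $\E\,\Xi_N(I)\le1$ for every interval $I$ of length $\delta$. Let $K=\log(32L/\delta)$. Then for all $A>0$,
\[
\P\Big(\sup_x|\Nc(x)-\E\,\Nc(x)|>(1+A)K+3\Big)\le2e^{K-3\beta A^2K/4}\ .
\]
\end{proposition}

\proof We may assume that the interval is $[0,L]$. Let
\[
\psi(s,t)=t^{-2}\,\mathbf 1_{0<s<t}\big(\mathbf 1_{\delta<t<2L}+2\cdot\mathbf 1_{2L<t<4L}\big)\ .
\]
The function \eqref{rep} vanishes for $x\le0$ and equals $\min(x/\delta,1)$ for $0<x\le2L$. Moreover, $\iint|\psi|=\log(8L/\delta)\le K$ and $\iint(t-s)^2\psi^2=K/3$. For $a\in\delta\Z\cap[-\delta,L+\delta]$, let $X_a=\sum_jf(\lambda_j-a)$. By \eqref{main} and Markov's inequality,
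\[
\P\big(|X_a-\E X_a|>(1+A)K\big)\le2e^{-3\beta A^2K/4}\ ,
\]
and there are at most $e^K$ such points $a$. If $x\in[0,L]$ and $a\le x<a+\delta$, then $X_{a+\delta}\le\Nc(x)\le X_{a-\delta}$. Finally, $\E X_{a-\delta}-\E X_{a+\delta}\le\E\,\Xi_N\big((a-\delta,a+2\delta]\big)\le3$.\qed

\subsection{General context}\label{sect:context}

From now on we work with $\P_N^V$. We denote by $C,c$ positive constants which do not depend on $N$.

We first confine the particles. Given $\lambda_2,\dots,\lambda_N$, the density of $\lambda_1$ is proportional to
\[
\rho(x)=e^{-\beta NV(x)/2}\prod_{k\ge2}|x-\lambda_k|^\beta\le e^{-\beta NV(x)/2}(1+|x|)^{\beta N}\prod_{k\ge2}(1+|\lambda_k|)^\beta\ .
\]
Since $\frac12\int_{-1}^1\log|x-y|\,dx\ge\log(1+|y|)-C$, Jensen's inequality gives $\int_{-1}^1\rho\ge e^{-CN}\prod_{k\ge2}(1+|\lambda_k|)^\beta$. By \eqref{growth}, if $R$ is large, all the particles lie in $J=[-R,R]$ with probability at least $1-e^{-N}$. We take $\supp\mu_V$ in the interior of $J$ and \emph{condition on this event}. This produces another log-gas, and changes probabilities and expectations of bounded linear statistics by $O(Ne^{-N})$. As $\nu_N$ has total mass zero, lemma~\ref{lem:Lp} gives
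\begin{equation}\label{LpJ}
\|\nu_Nf\|_2\le C\|f'\|_{L^p(J)}\qquad\text{for all }f\in W^{1,p}(J)\ .
\end{equation}

We use two classical facts. First, $\bar\mu_N=N^{-1}\E\,\Xi_N$ converges weakly to $\mu_V$, which has no atoms \cite[Thm.~2.6.1]{AGZ}. Second, there is a constant $F$ such that $u(z)=\int\log|z-y|\,\mu_V(dy)+F$ is continuous on $\C$ and
\begin{equation}\label{EL}
u\le V/2\quad\text{on }\R\ ,\qquad u=V/2\quad\text{on }\supp\mu_V\ ;
\end{equation}
see \cite[Chap.~I]{ST}.

Next we recall the loop equation, as in \cite{Jo}. Let $\xi$ be smooth and complex-valued, with compact support in an open subset of $J$ on which $V$ is $C^1$. Set $k_\xi(x,y)=\frac{\xi(x)-\xi(y)}{x-y}$ and
\[
\mathcal A_\xi=\frac\beta2\iint k_\xi\,d\Xi_N\,d\Xi_N+\Big(1-\frac\beta2\Big)\Xi_N\xi'-\frac{\beta N}2\,\Xi_N(\xi V')\ .
\]
If $g$ is smooth and real and $\Phi=e^{i\nu_Ng}$, an integration by parts gives
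\begin{equation}\label{loop}
\E[\Phi\,\mathcal A_\xi]=-i\,\E\big[\Phi\,\Xi_N(\xi g')\big]\ .
\end{equation}
In particular $\E\,\mathcal A_\xi=0$. To control the double integral, let $k$ be smooth and symmetric on $\R^2$. Then
\begin{equation}\label{quad}
\iint k\,d\Xi_N\,d\Xi_N=N^2\iint k\,d\bar\mu_N\,d\bar\mu_N+2N\,\nu_N\Big(\int k(\cdot,y)\bar\mu_N(dy)\Big)+\iint k\,d\nu_N\,d\nu_N\ .
\end{equation}
The last term is bounded in $L^1(\P)$ by $C\|k\|_{C^5}$. Indeed, on $J^2$ we can expand $k$ in a Fourier series $\sum c_{mn}e_m(x)e_n(y)$ with $|c_{mn}|\le C\|k\|_{C^5}(1+|m|+|n|)^{-5}$, and $\|\nu_Ne_m\|_2\le C|m|$ by \eqref{LpJ}.

\subsection{Rigidity}\label{sect:rigid}

Let $0<\kappa<1$ be a H\"older exponent of $V$ on $[-R-1,R+1]$ and let $r=N^{-1/\kappa}$. We will show that the particles are nearly extremal for weighted polynomial interpolation. Random Lagrange polynomials were used for planar Coulomb gases by Ameur \cite{Am}, and the passage to a discrepancy bound is in the spirit of Blatt \cite{Bl}.

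\begin{lemma}\label{lem:u}
We have $u(z)\le V(x)/2+C|z-x|^\kappa$ for all $x\in J$ and $z\in\C$. Moreover, $\mu_V(I)\le C|I|^\kappa$ for every interval $I$.
\end{lemma}

\proof For real $z$, the first bound follows from \eqref{EL}, the H\"older continuity of $V$ and the logarithmic growth of $u$. It extends to $\C$ because $u$ is the Poisson integral of its values on $\R$ and $\kappa<1$. For $x\in\supp\mu_V$ and $y>0$, it gives $\frac12\log2\cdot\mu_V[x-y,x+y]\le u(x+iy)-u(x)\le Cy^\kappa$.\qed

\begin{lemma}\label{lem:poly}
Let $q$ be a polynomial of degree at most $N$ and let $\|q\|=\max_J|q|e^{-NV/2}$. Then
\begin{align}
&|q(z)|\le\|q\|e^{Nu(z)}&&\text{for }z\in\C\ ,\label{BW}\\
&|q(z)-q(x)|\le C\|q\|e^{NV(x)/2}|z-x|/r&&\text{for }x\in J,\ |z-x|\le r/2\ ,\label{Bern}\\
&\|q\|^\beta\le Cr^{-1}\int_J|q|^\beta e^{-\beta NV/2}dx\ .\label{Nik}
\end{align}
\end{lemma}

\proof The function $\log|q|-Nu$ is subharmonic off $\supp\mu_V$ and bounded above at infinity. By \eqref{EL}, it is at most $\log\|q\|$ on $\supp\mu_V$, which proves \eqref{BW}. By lemma~\ref{lem:u}, $|q|\le C\|q\|e^{NV(x)/2}$ on the disk of radius $r$ around $x$, and Cauchy's estimate gives \eqref{Bern}. Applying \eqref{Bern} at a point where the maximum $\|q\|$ is attained, we get $|q|e^{-NV/2}\ge c\|q\|$ on a subinterval of $J$ of length $cr$. This gives \eqref{Nik}.\qed\\

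\noindent{\it Proof of theorem~\ref{thm:rigid}.} Let $p_N(z)=\prod_k(z-\lambda_k)$ and $q_j(z)=\prod_{k\ne j}(z-\lambda_k)$. Given the other particles, $\lambda_j$ has a density on $J$ proportional to $|q_j|^\beta e^{-\beta NV/2}$. By \eqref{Nik}, this density is at most
\begin{equation}\label{dens}
Cr^{-1}\Big(\frac{|q_j(x)|e^{-NV(x)/2}}{\|q_j\|}\Big)^\beta\le Cr^{-1}\ .
\end{equation}
So proposition~\ref{prop:count} applies with $\delta=cr/N$, and this proves \eqref{rigid1}.

Let $\epsilon=N^{-A}$ with $A$ large. By \eqref{dens}, with probability at least $1-CNr^{-1}\epsilon^\beta\ge1-N^{-D-1}$,
\begin{equation}\label{good}
|q_j(\lambda_j)|\ge\epsilon\|q_j\|e^{NV(\lambda_j)/2}\qquad\text{for all }j\ .
\end{equation}
The rest of the argument is deterministic. We record for later use that \eqref{BW} and \eqref{good} imply
\begin{equation}\label{outlier}
V(\lambda_j)/2-u(\lambda_j)\le AN^{-1}\log N\qquad\text{for all }j\ .
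\end{equation}

Choose $\delta=N^{-A'}$ with $A'$ so large that $\delta\le c\epsilon r$ and $N\delta^{\kappa/2}\le1$. On the circle $|z-\lambda_j|=\delta$, by \eqref{Bern}, \eqref{good}, lemma~\ref{lem:u} and the bound $\|p_N\|\le2R\|q_j\|$,
\[
|p_N(z)|=\delta|q_j(z)|\ge\tfrac12\delta\epsilon\|q_j\|e^{NV(\lambda_j)/2}\ge c\,\delta\epsilon\|p_N\|e^{Nu(z)}\ .
\]
Let $\Omega$ be the complement of the $N$ disks bounded by these circles. The function $Nu-\log|p_N|$ is subharmonic on $\Omega$ and bounded at infinity. By the maximum principle and \eqref{BW},
\[
c\,\delta\epsilon\|p_N\|\le|p_N|e^{-Nu}\le\|p_N\|\qquad\text{on }\Omega\ .
\]
Set $\mathcal L(z)=\int\log(z-y)\,(\Xi_N-N\mu_V)(dy)$. Then $\Re\mathcal L=\log|p_N|-Nu+NF$ oscillates by at most $C\log N$ on $\Omega$ and vanishes at infinity. Hence $|\Re\mathcal L|\le C\log N$ on $\Omega$. The gradient estimate for harmonic functions gives
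\[
N|s_N(z)-m_V(z)|=|\mathcal L'(z)|\le\frac{C\log N}{\Im z}\qquad\text{for }\Im z\ge2\delta\ ,
\]
which proves \eqref{rigid2}.

Since $\mathcal L$ is analytic on $\{|z|>R+1\}$ and vanishes at infinity, the Borel--Carath\'eodory inequality gives $|\mathcal L|\le C\log N$ for $|z|\ge2R+2$. Integrating $\mathcal L'$ along vertical lines, we get $|\mathcal L(x+2i\delta)|\le C(\log N)^2$ for all $x\in\R$. Now $\frac1\pi\Im\mathcal L$ is the Poisson integral of $h(x)=\Nc(x)-N\mu_V(x,\infty)$, and $|h|\le N$. By lemma~\ref{lem:u} and the monotonicity of $\Nc$, we have $h\le h(x)+C$ on $[x,x+2\sqrt\delta]$. The Poisson kernel at $x+\sqrt\delta+2i\delta$ has mass $O(\sqrt\delta)=O(1/N)$ outside this interval. Therefore $h(x)\ge-C(\log N)^2$. The point $x-\sqrt\delta+2i\delta$ gives the upper bound in the same way, and this proves \eqref{rigid3}.\qed

\subsection{Mesoscopic fluctuations}\label{sect:clt}

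We may assume that $x_0=0$ and $p<\infty$. Let $\varrho=\varrho_V(0)$ and $a=1-1/p>0$. Fix a smooth real cutoff $\chi$ which equals $1$ on some interval $[-2\eta_0,2\eta_0]$ and is supported where the hypotheses of theorem~\ref{thm:clt} hold. Then $G=\chi V'$ belongs to $W^{1,p}(\R)$, so it is $a$-H\"older. For $|z|\le\eta_0$ with $\Im z>0$, put
\[
r_z(y)=\frac1{y-z}\ ,\qquad\xi_z=\chi r_z\ ,\qquad\omega_z=(1-\chi)r_z\ ,\qquad v_z=\big(G-G(0)\big)r_z\ .
\]
The function $\omega_z$ is smooth uniformly in $z$, up to $z=0$. We have $k_{\xi_z}(x,y)=-r_z(x)r_z(y)-k_{\omega_z}(x,y)$ and $\xi_zV'=V'(0)r_z+v_z$. Hence, with $s=s_N(z)$,
\begin{equation}\label{B}
\mathcal B(z):=-\frac{2\mathcal A_{\xi_z}}{\beta N^2}=s^2+V'(0)s+\frac{\Xi_Nv_z}N+\frac1{N^2}\iint k_{\omega_z}d\Xi_N\,d\Xi_N+\Big(1-\frac2\beta\Big)\frac{\Xi_N\xi_z'}{N^2}\ .
\end{equation}
Let $\bar s(z)=\E\,s_N(z)$ and $\eta=\Im z$. Theorem~\ref{thm:conc} and the bound $|\xi_z'|\le|r_z|^2+C$ give
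\begin{equation}\label{apriori}
\|s-\bar s\|_2\le\frac C{N\eta}\ ,\qquad\frac{\E|\Xi_N\xi_z'|}{N^2}\le\frac{\Im\bar s}{N\eta}+\frac CN\ .
\end{equation}
Because the first estimate is known in advance, the mean can be computed without a bootstrap over scales.

\begin{lemma}\label{lem:mean}
If $\ell\to0$ and $N\ell\to\infty$, then $\bar s(\ell w)\to-V'(0)/2+i\pi\varrho$ for every $w$ with $\Im w>0$. Consequently, if $\phi$ is continuous and $\phi(x)=O(|x|^{-3})$, then $(N\ell)^{-1}\E\,\Xi_N\phi_\ell\to\varrho\int\phi$.
\end{lemma}

\proof Let $M=\sup\{|\bar s(i\eta)|:1/N\le\eta\le\eta_0\}$, so that $\bar\mu_N[-\eta,\eta]\le2M\eta$ in this range. Since $|v_{i\eta}(y)|\le C(|y|+\eta)^{a-1}$, a sum over dyadic shells gives $\int|v_{i\eta}|\,d\bar\mu_N\le C(1+M)$. The equation $\E\,\mathcal B(i\eta)=0$ and \eqref{apriori} now yield $M^2\le C(1+M)$. Thus $M\le C$ and
\begin{equation}\label{wegner}
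\bar\mu_N[-\eta,\eta]\le C\eta\qquad\text{for all }\eta\ge1/N\ .
\end{equation}

Take $z=\ell w$, so that $|y-z|\ge c(|y|+\ell)$. By \eqref{wegner}, $\Im\bar s(z)\le C$, and the interval $[-\epsilon,\epsilon]$ contributes $O(\epsilon^a)$ to $\int v_z\,d\bar\mu_N$. Outside this interval, $v_z$ converges uniformly to $v_0$. Using $\bar\mu_N\to\mu_V$, \eqref{quad} and \eqref{apriori} in the equation $\E\,\mathcal B(z)=0$, we obtain $Q(\bar s(z))\to0$, where
\[
Q(X)=X^2+V'(0)X+\int v_0\,d\mu_V+\iint k_{\omega_0}\,d\mu_V\,d\mu_V\ .
\]
This polynomial is real and does not depend on the sequence $\ell$. If $\ell\to0$ slowly enough, then $\bar s(i\ell)-m_V(i\ell)\to0$, while $\Im m_V(i\ell)\to\pi\varrho$. So the roots of $Q$ are $-V'(0)/2\pm i\pi\varrho$. Since $\Im\bar s>0$, the first claim follows for every admissible sequence $\ell$.

The imaginary part of this limit says that the Poisson integrals of the measures $\ell^{-1}\bar\mu_N(\ell\,dx)$ converge to that of $\varrho\,dx$. These measures therefore converge vaguely to $\varrho\,dx$, and the integrals of $(1+x^2)^{-1}$ remain bounded. This gives the second claim.\qed\\

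\begin{lemma}\label{lem:lin}
Under the same conditions, with $z=\ell w$ and $S_w=\nu_N(r_w)_\ell$,
\[
\E\,\big|N\ell\,\mathcal B(z)-2\pi i\varrho\,S_w\big|\to0\ .
\]
\end{lemma}

\proof Since $\E\,\mathcal B(z)=0$, we may center each term in \eqref{B}. We have $S_w=N\ell(s-\bar s)$, and $\|S_w\|_2\le C$ by theorem~\ref{thm:conc}. After multiplication by $N\ell$, the first two terms contribute
\[
\big(2\bar s+V'(0)\big)S_w+\frac{S_w^2-\E S_w^2}{N\ell}\ ,
\]
which is $2\pi i\varrho\,S_w+o(1)$ in $L^1(\P)$ by lemma~\ref{lem:mean}. By \eqref{quad} and \eqref{LpJ}, the double integral contributes $O(\ell)$. Since $\xi_z'=-r_z^2-\omega_z'$, theorem~\ref{thm:conc} gives $\|\nu_N\xi_z'\|_2\le C\ell^{-2}$, so the last term contributes $O(1/N\ell)$.

It remains to bound $\ell\,\nu_Nv_z$. Take a dyadic partition of unity $(\theta_j)_{j\ge0}$ on $J$, where $\theta_j$ is supported in $[-2d_j,2d_j]$ with $d_j=2^j\ell$, vanishes on $[-d_j/2,d_j/2]$ if $j\ge1$, and satisfies $|\theta_j'|\le C/d_j$. On the support of $\theta_j$, we have $|r_z|\le C/d_j$ and $|G-G(0)|\le Cd_j^a$. Hence
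\[
\big|(\theta_jv_z)'\big|\le C\big(|G'|/d_j+d_j^{a-2}\big)\ ,\qquad\big\|(\theta_jv_z)'\big\|_{L^p}\le C/d_j\ .
\]
By lemma~\ref{lem:Lp}, $\|\nu_N(\theta_jv_z)\|_2\le Cd_j^{a-1}$. Summing over $j$ gives $\ell\|\nu_Nv_z\|_2\le C\ell^a\to0$.\qed\\

\noindent{\it Proof of theorem~\ref{thm:clt}.} Let $\mathscr R\subset\W$ be the space of real functions which are finite linear combinations of the $r_w$, $w\notin\R$. Let $\langle\cdot,\cdot\rangle$ be the complex bilinear form associated with $\|\cdot\|_{H^{1/2}}^2$. From the definition, $\langle r_v,r_w\rangle=\frac1{4\pi^2}(\int r_vr_w)^2$. This equals $-(w-v)^{-2}$ if $v$ and $w$ lie in opposite half-planes, and $0$ otherwise. By the residue theorem, it follows that
\begin{equation}\label{form}
\langle g,r_w\rangle=\frac1{2\pi i}\int g'r_w\qquad\text{for }g\in\mathscr R,\ \Im w>0\ .
\end{equation}

Let $g\in\mathscr R$, $\Phi=e^{i\nu_Ng_\ell}$, $z=\ell w$ and $\phi=g'r_w$. The loop equation \eqref{loop} with $\xi=\xi_z$ reads
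\[
\E\big[\Phi\,N\ell\,\mathcal B(z)\big]=\frac{2i}\beta\,\E\Big[\Phi\,\frac{\Xi_N(\chi\phi_\ell)}{N\ell}\Big]\ .
\]
We have $|(1-\chi)\phi_\ell|\le C\ell^3$ and $\|\nu_N\phi_\ell\|_2\le C$. By lemma~\ref{lem:mean}, the last fraction therefore converges to $\varrho\int\phi$ in $L^1(\P)$. Lemma~\ref{lem:lin} and \eqref{form} give
\begin{equation}\label{stein}
\E[\Phi\,S_w]=\frac{2i}\beta\langle g,r_w\rangle\,\E\Phi+o(1)\ .
\end{equation}
Replacing $g$ by $-g$ and conjugating shows that \eqref{stein} also holds for $\Im w<0$. By linearity, the characteristic function $\varphi_N(t)=\E\,e^{it\nu_Ng_\ell}$ satisfies, for each $t$,
\[
\varphi_N'(t)+\frac2\beta\,t\,\|g\|_{H^{1/2}}^2\,\varphi_N(t)\to0\ .
\]
The l.h.s.\ is bounded on compact sets of $t$, uniformly in $N$. Integrating this equation proves \eqref{clt} for $g\in\mathscr R$.

The space $\mathscr R$ is dense in $\W$. Indeed, if $f$ is orthogonal to $\mathscr R$, then $\int(1+x^2)f'(x)(x-w)^{-2}dx=0$ for all $w\notin\R$. So the Poisson integral of $(1+x^2)f'$ is constant, and $\int f'=0$ forces $f=0$. Moreover, $\|f\|_{H^{1/2}}\le[f]/2\pi$. This follows from the substitution $x=\tan(\theta/2)$, under which the squares of the two sides become $\sum|k||\hat f_k|^2$ and $\sum k^2|\hat f_k|^2$. Finally, theorem~\ref{thm:conc} gives $\|\nu_N(f-g)_\ell\|_2\le C[f-g]$ uniformly in $N$. Hence \eqref{clt} extends to all $f\in\W$.\qed

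\section{The regularized characteristic polynomial}\label{sect:fbm}

Fix $\eta>0$ and, with $p_N(z)=\prod_j(z-\lambda_j)$, let
\[
W_N(t)=\log\big|p_N\big(x_0+\ell(t+i\eta)\big)\big|-\log\big|p_N(x_0+i\ell\eta)\big|\ .
\]
Let $B_0$ be the centered Gaussian process with $B_0(0)=0$ and
\[
\E\big(B_0(t)-B_0(s)\big)^2=\frac12\log\Big(1+\frac{(t-s)^2}{4\eta^2}\Big)\ .
\]
This regularized fractional Brownian motion with Hurst index $0$ was obtained as the limit of $W_N-\E W_N$ for the GUE in \cite{FKS}, and for one-cut unitary ensembles in \cite{La}. The one-cut condition was used there for the variance estimates, and theorem~\ref{thm:conc} makes it unnecessary.

\begin{theorem}
Under the assumptions of theorem~\ref{thm:clt}, for any $T>0$, the process $W_N-\E W_N$ converges in law in $C[-T,T]$ to $\sqrt{2/\beta}\,B_0$.
\end{theorem}

\proof We have $W_N(t)=\Xi_N(g_t)_\ell$, where $g_t=-\int_0^t\Re r_{\tau+i\eta}\,d\tau\in\W$. Since $[g_t-g_s]\le C|t-s|$ on $[-T,T]$, theorem~\ref{thm:conc} and Kolmogorov's criterion give tightness. The finite-dimensional distributions converge by theorem~\ref{thm:clt}, and
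\[
\|g_t-g_s\|_{H^{1/2}}^2=-\frac12\Re\int_s^t\!\!\int_s^t\frac{d\tau\,d\tau'}{(\tau-\tau'+2i\eta)^2}=\frac12\log\Big(1+\frac{(t-s)^2}{4\eta^2}\Big)\ .
\]
This identifies the limit.\qed

\appendix

\section{The CLT in the global regime}\label{A:global}

Johansson's CLT \cite{Jo} is usually stated for an equilibrium density which vanishes like a square root at the edges. Singular points are allowed in \cite{BLS}, under linear constraints on the test function. Theorem~\ref{thm:conc} shows that the behavior at the edges is irrelevant. We denote by $T_k$ and $U_k$ the Chebyshev polynomials of the first and second kind.

\begin{theorem}
Let $\beta>0$, $p>1$, and let $V$ be locally H\"older continuous. Suppose that $\supp\mu_V=[-1,1]$ and that $u<V/2$ outside this interval. Suppose also that, on the open interval $(-1,1)$, we have $V\in W^{2,p}_{\rm loc}$ and $\mu_V$ has a continuous positive density $\varrho_V$. If $f\in W^{1,p}_{\rm loc}(\R)$ is bounded and $f=\sum_{k\ge0}c_k(f)T_k$ on $[-1,1]$, then
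\[
\nu_Nf\ \Rightarrow\ \mathrm N\Big(0,\frac1{2\beta}\sum_{k\ge1}k\,c_k(f)^2\Big)\ .
\]
\end{theorem}

\proof We may assume $p<\infty$. Let $H\zeta(x)=\mathrm{p.v.}\int\frac{\zeta(y)}{x-y}dy$. By \eqref{EL}, $H\varrho_V=V'/2$ on $(-1,1)$. So for $\xi\in C_c^\infty(-1,1)$,
\begin{equation}\label{comm}
\int k_\xi(\cdot,y)\,\mu_V(dy)-\tfrac12\xi V'=-H(\xi\varrho_V)\ .
\end{equation}
The l.h.s.\ belongs to $W^{1,p}(\R)$, on which $H$ is bounded and invertible. Hence $\varrho_V\in W^{1,p}_{\rm loc}(-1,1)$.

The function $\int k_\xi(\cdot,y)(\bar\mu_N-\mu_V)(dy)$ tends to $0$ in $C^1(J)$. By \eqref{LpJ}, \eqref{quad}, \eqref{comm} and $\E\,\mathcal A_\xi=0$, we get $N^{-1}\mathcal A_\xi=-\beta\,\nu_NH(\xi\varrho_V)+o(1)$ in $L^1(\P)$. Let $g$ be a real polynomial and $\Phi=e^{i\nu_Ng}$. The loop equation \eqref{loop} gives
\begin{equation}\label{stein2}
\E\big[\Phi\,\nu_NH\zeta\big]=\frac i\beta\,\E\Phi\int\zeta g'+o(1)
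\end{equation}
for $\zeta=\xi\varrho_V$. Since $\varrho_V>0$, every $\zeta\in C_c^\infty(-1,1)$ is a limit in $W^{1,p}$ of such functions. By \eqref{LpJ}, formula \eqref{stein2} holds for all these $\zeta$.

Now let $\zeta_k=\sqrt{1-x^2}\,U_{k-1}\mathbf 1_{[-1,1]}$. By a dyadic partition of unity, $\zeta_k$ is the sum of a function in $C_c^\infty(-1,1)$ and of terms $2^{-j/2}b_j^\pm\big(2^j(1\mp x)\big)$, where the $b_j^\pm$ are supported in $[1/4,4]$ with uniformly bounded derivatives of each order. We have $[Hb_j^\pm]\le C$, and $H$ commutes with affine maps up to a sign. By theorem~\ref{thm:conc}, the $j$-th terms contribute $O(2^{-j/2})$ to $\|\nu_NH\zeta_k\|_2$, uniformly in $N$. Thus \eqref{stein2} holds for $\zeta_k$.

The difference $H\zeta_k-\pi T_k$ vanishes on $[-1,1]$ and equals $-\pi\operatorname{sgn}(x)\sqrt{x^2-1}\,U_{k-1}(x)$ elsewhere. Decompose it dyadically in the same way. The part within distance $\epsilon$ of $\pm1$ contributes $O(\sqrt\epsilon)$ in $L^2(\P)$. By \eqref{outlier}, with probability at least $1-N^{-3}$ there is no particle in the support of the remaining part. Therefore $\|\nu_N(H\zeta_k-\pi T_k)\|_2\to0$. Since $\int\zeta_kg'=\frac\pi2k\,c_k(g)$, we obtain
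\[
\E[\Phi\,\nu_NT_k]=\frac{i\,k\,c_k(g)}{2\beta}\,\E\Phi+o(1)\ .
\]
As in section~\ref{sect:clt}, this proves the CLT for polynomials. These are dense in $W^{1,p}(J)$, and the limiting variance is continuous on this space because $W^{1,p}\subset H^{1/2}$ on the circle. We conclude by \eqref{LpJ}.\qed

\end{document}
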